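# The real spectrum compactification of a representation space is a finite polyhedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston compactified Teichmüller space to a closed ball on which the mapping class group acts. M. Wolff showed that the same construction degenerates on the other components of the space of surface group representations in $PSL(2,\mathbb R)$. We prove that the real spectrum compactification never degenerates: for every finitely generated group and every real reductive target, it is a finite polyhedron with collared boundary. In particular, each component of non-zero Euler class compactifies, equivariantly for the mapping class group, to a closed disc bundle over a symmetric product of the surface. We also prove that Wolff's oriented compactification, which lies between the two, fails to be a manifold with boundary on every non-extremal component in genus at least $4$.

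**Contents.** 1. Introduction. 2. Preliminaries. 3. Compactifications, collars and orientation.

## 1 Introduction

Fix a group $\Gamma$ with a finite generating set $S$, and a real reductive matrix group $G$. We write $X(\Gamma,G)$ for the biggest Hausdorff quotient of $Hom(\Gamma,G)$ under conjugation. The group $Out(\Gamma)$ acts on this space, which carries the proper function
$$\psi(\rho)=\inf_{h\in G}\ \sum_{s\in S}\|h\rho(s)h^{-1}\|^2 .$$

Our main example is $\Gamma=\pi_1\Sigma_g$, where $\Sigma_g$ is a closed oriented surface of genus $g\ge2$, and $G=PSL(2,\mathbb R)$. As in [Wo], the space is then denoted $m_g^o$. By W. Goldman [Go2], its components $m^o_{g,k}$ are indexed by the Euler class $k$, with $|k|\le 2g-2$, and the two extremal ones are copies of Teichmüller space. For $k\neq0$, N. Hitchin [Hi1, §10] identified $m^o_{g,k}$ with a complex vector bundle $E_{g,k}$ of rank $g-1+|k|$ over the symmetric product $Sym^{2g-2-|k|}(\Sigma_g)$.

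W. Thurston's compactification of Teichmüller space [FLP] has three properties:

1. the mapping class group acts on it;
2. its ideal points give actions on $\mathbb R$-trees, which record how lengths grow;
3. it is a compact manifold whose interior is the original space.

J. Morgan and P. Shalen [MS], M. Bestvina [Be], F. Paulin [Pau] and A. Parreau [Par] extended the first two properties to general representation spaces. M. Wolff [Wo] discovered that the third is then lost. For $g\geq4$, the Thurston sphere lies in the boundary of every other component, as a nowhere dense subset. He introduced an oriented compactification $\overline{m_g^o}$, by fat $\mathbb R$-trees, which keeps the components apart. This left two questions. Does the orientation remove all the degeneracy? If not, does any compactification have all three properties?

We answer both. The compactification which works is the *real spectrum compactification* $\widehat X$, introduced by G. Brumfiel [Br1] for Teichmüller space and developed in general by M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti [BIPP]. Its ideal points are represented by representations over non-Archimedean real closed fields. It is metrizable, $Out(\Gamma)$ acts on it, and it maps equivariantly onto the compactifications by lengths [Br1, BIPP] and onto Wolff's oriented compactification (V. Jaeck [Ja]). It was known to preserve connected components and to satisfy a Hopf fixed point theorem [Br2]. To our knowledge its homeomorphism type had not been determined, even for Teichmüller space. We write $\partial X=\widehat X\smallsetminus X$.

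**Theorem 1.1.** *Let $X=X(\Gamma,G)$, with $\Gamma$ finitely generated and $G$ real reductive. For all large $R$, the pair $(\widehat X,\partial X)$ is homeomorphic to $(\{\psi\le R\},\{\psi=R\})$. It is a pair of finite polyhedra, and $\partial X$ has a collar neighbourhood in $\widehat X$.*

On the components studied by Wolff, this gives the analogue of Thurston's theorem.

**Theorem 1.2.** *Let $g\ge2$ and $0<|k|\le 2g-2$. The real spectrum compactification of $m^o_{g,k}$ is a compact manifold with interior $m^o_{g,k}$, homeomorphic to the closed disc bundle of $E_{g,k}$. Its ideal points form a closed manifold of dimension $6g-7$, a sphere bundle over $Sym^{2g-2-|k|}(\Sigma_g)$.*

In particular, Brumfiel's compactification of Teichmüller space is a closed ball. The same proof applies in higher rank.

**Corollary 1.3.** *For every split real simple adjoint group $G$, the real spectrum compactification of a Hitchin component of $X(\pi_1\Sigma_g,G)$ is a closed ball.*

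On the other hand, the orientation alone is not enough.

**Theorem 1.4.** *Let $g\ge4$ and $|k|\le 2g-3$. The closure of $m^o_{g,k}$ in the oriented compactification contains a point all of whose small neighbourhoods meet $m^o_{g,k}$ in a disconnected set. Hence this closure is not a manifold with interior $m^o_{g,k}$.*

Theorem 1.1 is a case of a statement in real algebraic geometry, whose terms are defined in section 2.

**Theorem 1.5.** *Let $\mathbb K\subset\mathbb R$ be a countable real closed field, $X\subset\mathbb R^n$ a closed semialgebraic set defined over $\mathbb K$, and $\widehat X$ the space of closed points of its real spectrum over $\mathbb K$. Let $\psi\colon X\to[0,\infty)$ be proper, continuous and semialgebraic. For all large $R$ there is a homeomorphism*
$$h\colon(\widehat X,\partial X)\longrightarrow(\{\psi\le R\},\{\psi=R\}),$$
*and $\partial X$ is collared in $\widehat X$. If a finite partition of $X$ into semialgebraic sets over $\mathbb K$ is given, we may require that $h(x)$ lie in the same piece as $x$ for all $x\in X$.*

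Taking for $\mathbb K$ a field which contains all the coefficients involved, we obtain:

**Corollary 1.6.** *Every countable group of polynomial automorphisms, or of semialgebraic homeomorphisms, of $\mathbb R^n$ extends to a compactification of $\mathbb R^n$ homeomorphic to the closed $n$-ball.*

Countability matters. For $\mathbb K=\mathbb R$ one gets the semialgebraic Stone–Čech compactification, which J. Fernando and J. Gamboa [FeG] showed is very rarely a semialgebraic set.

The idea of the proof of theorem 1.5 is to write $\widehat X$ as the inverse limit of a sequence of semialgebraic compactifications with collared boundary. We show that every map between two of these is a uniform limit of homeomorphisms. For this we use a controlled form of the uniqueness of semialgebraic neighbourhoods, due to J. Milnor [Mi] and A. Durfee [Du]. The passage to the limit is M. Brown's argument [Bro]. The resulting homeomorphism is not explicit, and we do not claim that $Out(\Gamma)$ acts piecewise linearly.

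The closest precedent we know is the work of J. Hubbard, P. Papadopol and V. Veselov [HPV], who compactified Hénon maps by an infinite sequence of real oriented blow-ups. Closed ball compactifications of a different kind have been constructed for higher Teichmüller spaces of surfaces with boundary [FG, Le], and for a maximal component of $PSL(2,\mathbb R)\times PSL(2,\mathbb R)$ [MOT].

Section 2 collects the background on representation spaces, real spectra, stratifications and fat trees. Theorem 1.5 is proved in sections 3.1 to 3.3. Section 3.4 identifies the manifolds obtained, and section 3.5 proves theorem 1.4.

## 2 Preliminaries

Throughout, $\mathbb K\subset\mathbb R$ is a countable real closed field. A *$\mathbb K$-set* is a semialgebraic subset of some $\mathbb R^n$ defined with coefficients in $\mathbb K$. A *$\mathbb K$-map* is a continuous map whose graph is a $\mathbb K$-set. Closures, connected components and images under $\mathbb K$-maps of $\mathbb K$-sets are $\mathbb K$-sets [BCR, Chapters 2 and 5].

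### 2.1 The representation spaces

Here, as in [BIPP], $\mathbb K$ is the field of real algebraic numbers. By a *real reductive group* we mean an open subgroup $G$ of a real algebraic subgroup of $SL(n,\mathbb R)$, defined over $\mathbb K$ and stable under transposition. Examples are $PSL(2,\mathbb R)$, $Isom^+(\mathbb H^n)$, and the complex reductive groups. Put $K=G\cap O(n)$.

The set $Hom(\Gamma,G)$ is a closed $\mathbb K$-set in the Euclidean space $M_n(\mathbb R)^S$. Let $\mathcal M$ be the closed subset of representations of minimal norm in their conjugacy class. By R. Richardson and P. Slodowy [RS], the closure of each conjugacy class meets $\mathcal M$ in exactly one $K$-orbit, and $X(\Gamma,G)$ is homeomorphic to $\mathcal M/K$.

Generators of the algebra of $K$-invariant polynomials embed $\mathcal M/K$ as a closed $\mathbb K$-set. The quotient map from $Hom(\Gamma,G)$ is then a $\mathbb K$-map, and $Out(\Gamma)$ acts by $\mathbb K$-maps (see [BIPP]). The function $\psi$ is induced by the squared norm on $\mathcal M$, so it is a proper $\mathbb K$-map. Thus theorem 1.1 follows from theorem 1.5 and the triangulation theorem recalled below.

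**Lemma 2.1.** *Let $X_0$ be a component $m^o_{g,k}$ with $k\ne0$, or a Hitchin component. Then $\psi$ is a smooth function on the manifold $X_0$.*

**Proof.** The representations concerned have closed conjugacy classes and trivial centralizers, and are smooth points of $Hom(\Gamma,G)$ [Go1, Hi1, Hi2]. The number $\psi(\rho)$ is the minimum of $hK\mapsto\|h^{-1}\rho h\|^2$ on $G/K$. The second derivative of this function at the base point, along the geodesic directed by a symmetric element $\xi\neq0$ of the Lie algebra, is $4\|[\xi,\rho]\|^2>0$. The same holds at every point. So each critical point is a non-degenerate global minimum, and the implicit function theorem applies. $\square$

### 2.2 Recalls on the real spectrum

Let $X$ be a closed $\mathbb K$-set. Its real spectrum $\widetilde X$ is the set of ultrafilters of the Boolean algebra of $\mathbb K$-subsets of $X$. A basis of its topology consists of the sets $\{\alpha\mid U\in\alpha\}$, with $U$ an open $\mathbb K$-subset [BCR, §7.2]. This space is quasi-compact, and the closure of each point contains a closed point. By definition $\widehat X$ is the subspace of closed points.

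We use another description, which is standard. Let $B(X)$ be the set of bounded $\mathbb K$-maps $X\to\mathbb R$. It is countable.

**Proposition 2.2.** *The space $\widehat X$ is canonically homeomorphic to the closure $X^*$ of the image of $X$ in $\mathbb R^{B(X)}$.*

**Proof.** Each $f\in B(X)$ has a limit along each $\alpha\in\widetilde X$, because $\{f\le q\}$ or $\{f\ge q\}$ belongs to $\alpha$ for every rational $q$. This defines a continuous map $\lambda\colon\widetilde X\to X^*$. Its image is compact and contains $X$, so $\lambda$ is onto. It is constant on the closure of each point, so $\lambda(\widehat X)=X^*$.

Let $\alpha\neq\beta$ be closed points. If every closed member of $\alpha$ met every closed member of $\beta$, some ultrafilter would contain all these sets, and would lie in the closures of both $\alpha$ and $\beta$. So there are disjoint closed sets $F\in\alpha$ and $F'\in\beta$. The function $d(\cdot,F)/(d(\cdot,F)+d(\cdot,F'))$ shows that $\lambda(\alpha)\ne\lambda(\beta)$.

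Finally, open sets covering $\widehat X$ cover $\widetilde X$. Hence $\widehat X$ is quasi-compact, and the continuous bijection $\widehat X\to X^*$ is a homeomorphism. $\square$

Thus $\widehat X$ is compact and metrizable, and every $\mathbb K$-homeomorphism of $X$ extends to it. It is the disjoint union of the compactifications of the components of $X$.

### 2.3 Triangulations and stratifications

We need four classical theorems.

- **Triangulation** [BCR, Theorem 9.2.1]. A compact $\mathbb K$-set is $\mathbb K$-homeomorphic to a finite simplicial complex, in such a way that finitely many given $\mathbb K$-subsets are unions of open simplices.
- **Stratification** [BCR, §9.7]. A closed semialgebraic set has a finite Whitney stratification by smooth semialgebraic manifolds, in which finitely many given semialgebraic subsets are unions of strata.
- **Curve selection** [BCR, Theorem 2.5.5]. Every point in the closure of a semialgebraic set is the limit of a semialgebraic arc in that set.
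- **Thom's first isotopy lemma** [GM, Part I, §1.5]. Let $A$ be a closed Whitney stratified subset of a manifold, and $\varphi$ a smooth map from that manifold to an open interval $I$. Suppose that $\varphi|_A$ is proper and is a submersion on each stratum. Then there is a homeomorphism $A\cong N\times I$ under which $\varphi$ is the projection and each line $\{y\}\times I$ lies in one stratum.

### 2.4 Fat trees

This section is only used for theorem 1.4. Let $T$ be a countable simplicial tree with unit edges, and a minimal action of $\Gamma$ which fixes no point and no end. Suppose that the neighbours of each vertex are cyclically ordered, invariantly under $\Gamma$. After rescaling, $T$ is a fat $\mathbb R$-tree in the sense of [Wo].

In Wolff's topology, a sequence $\rho_j$ converges to $T$ if and only if there are numbers $t_j\to\infty$ and maps $\phi_j$ from the vertices of $T$ to $\mathbb H^2$ such that:

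- **(T1)** $d(\phi_j(x),\rho_j(\gamma)\phi_j(y))/t_j\to d_T(x,\gamma y)$ for all $x,y,\gamma$;
- **(T2)** if $x,y,z$ span a non-degenerate tripod, then for large $j$ the triangle $\phi_j(x),\phi_j(y),\phi_j(z)$ has the orientation of this tripod.

In [Wo] the scale is prescribed by $d(\rho)=\inf_x\max_{s\in S}d(x,\rho(s)x)$. This makes no difference, because (T1) implies $d(\rho_j)/t_j\to d(T)$. Indeed, the upper bound is immediate. For the lower bound, rescaled translation lengths $\ell$ converge, and the inequality $d(\rho)\ge\frac12\max_{s,s'\in S}\ell_\rho(ss')$ is an equality for trees.

The point $T$ has a countable basis of neighbourhoods, so we may argue with sequences.

## 3 Compactifications, collars and orientation

In sections 3.1 to 3.3 we fix a closed $\mathbb K$-set $X$ and a finite partition of $X$ into $\mathbb K$-sets. A map *respects the partition* if it sends each point of $X$ in its domain to a point of the same piece.

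### 3.1 Collared models

A *model* of $X$ is a compact $\mathbb K$-set $Y$ together with a $\mathbb K$-map embedding $X$ as a dense subset. Since $X$ is locally compact, $\partial Y=Y\smallsetminus X$ is closed. Inverse stereographic projection gives a first model.

A model $Y'$ *dominates* $Y$ if the identity of $X$ extends to a continuous map $f\colon Y'\to Y$. Then $f$ is a surjective $\mathbb K$-map and $f^{-1}(\partial Y)=\partial Y'$.

**Definition 3.1.** A model $Y$ is *collared* if it is equipped with a $\mathbb K$-map $t\colon Y\to[0,1]$ vanishing exactly on $\partial Y$, and a homeomorphism $\{t\le\frac12\}\cong\partial Y\times[0,\frac12]$. We require that $t$ be the second coordinate, and that each segment $\{y\}\times(0,\frac12]$ lie in one piece of the partition.

**Lemma 3.2.** *Every model is dominated by a collared model.*

**Proof.** Triangulate $Y$ compatibly with $\partial Y$ and with the partition, and subdivide barycentrically. Now a simplex whose vertices lie in $\partial Y$ is contained in $\partial Y$. Realize $Y$ as a subcomplex of a standard simplex. Write $y=(y',y'')$, where $y'$ collects the barycentric coordinates of the vertices in $\partial Y$. Let $t(y)$ be the sum of the coordinates of $y''$. It vanishes exactly on $\partial Y$.

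The map $y\mapsto y''/t(y)$ is a bounded $\mathbb K$-map on $X$. Let $Y'$ be the closure of its graph. This is a model dominating $Y$.

Let $L$ be the compact set of pairs $(a,b)$, each with coordinate sum $1$, such that $(a/2,b/2)\in Y$. Consider
$$L\times[0,\tfrac12]\to Y',\qquad (a,b,s)\mapsto\big(((1-s)a,\,sb),\ b\big).$$
This map is continuous and injective. It sends $L\times(0,\frac12]$ onto $\{0<t\le\frac12\}$, and hence, by compactness, $L\times\{0\}$ onto $\partial Y'$. For fixed $(a,b)$ and $s>0$, the point $((1-s)a,sb)$ stays in one open simplex, so in one piece of the partition. $\square$

### 3.2 Maps between collared models

The next lemma adds a control on distances to the uniqueness theorem of [Du]. The control comes from taking all the strata small.

**Lemma 3.3.** *Let $Y$ be a model, and let $u_0,u_1\colon Y\to[0,\infty)$ be continuous semialgebraic functions which vanish exactly on $\partial Y$. Let $\eta>0$ and let $C\subset X$ be compact. For every small $\delta>0$, and every $\delta'>0$ small enough with respect to $\delta$, there is a homeomorphism $\theta$ of $X$ such that:*

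- *$\theta$ is the identity on $C$, respects the partition, and moves points by less than $\eta$ in $Y$;*
- *$\theta$ maps $\{u_0\ge\delta'\}$ onto $\{u_1\ge\delta\}$, and $\{u_0=\delta'\}$ onto $\{u_1=\delta\}$.*

**Proof.** Replacing $Y$ by the graph of $(u_0,u_1)$, we may assume that $u_0,u_1$ are coordinates of the ambient space. Choose a Whitney stratification of $Y$ compatible with $\partial Y$, with the partition, and with a grid of small cubes, so that each stratum has diameter less than $\eta$.

For a stratum $Z\subset X$, let $Z'$ be the set of $y\in Z$ at which some convex combination of $du_0$ and $du_1$ vanishes on $T_yZ$. It is semialgebraic. We claim that its closure misses $\partial Y$.

Otherwise, curve selection gives a semialgebraic arc $y(\tau)\in Z'$ tending to $\partial Y$ as $\tau\to0^+$. For small $\tau$ the arc is differentiable, and the derivative of $u_i(y(\tau))$ has constant sign. Since $u_i(y(\tau))$ is positive and tends to $0$, this sign is positive for both $i=0$ and $i=1$. This contradicts $y(\tau)\in Z'$.

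We can therefore fix $\delta_0>0$ such that $\{u_1<\delta_0\}$ misses $C$ and all the sets $Z'$. Let $0<\delta<\delta_0$. By compactness we can choose successively $a>0$, then $b\in(0,\delta)$, and then any small $\delta'\in(0,a)$, so that
$$\{u_0\le a\}\subset\{u_1<\delta\},\qquad \{u_1\le b\}\subset\{u_0<a\},\qquad\{u_0\le\delta'\}\subset\{u_1<b\}.\tag{1}$$

Take a smooth function $\alpha$ on $\mathbb R$ with $\alpha(0)=0$, with $\alpha'>0$ on $(-\infty,a)$, and constant on $[a,\infty)$. Take a smooth function $\beta$ which vanishes on $(-\infty,b]$, with $\beta'>0$ on $(b,\infty)$. Put
$$\varphi=\alpha(u_0)+\beta(u_1),\qquad c_0=\alpha(\delta'),\qquad c_1=\alpha(a)+\beta(\delta),\qquad c_2=\alpha(a)+\beta(\delta_0).$$
Then $0<c_0<c_1<c_2$. By the third inclusion in (1), $\varphi-c_0$ has the same sign as $u_0-\delta'$ on $Y$. By the first, $\varphi-c_1$ has the same sign as $u_1-\delta$, and $\varphi-c_2$ the same sign as $u_1-\delta_0$.

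So the set $A=\{y\in Y\mid 0<\varphi(y)<c_2\}$ equals $\{0<u_1<\delta_0\}$, and $\varphi\colon A\to(0,c_2)$ is proper. By the second inclusion in (1), the non-negative coefficients of
$$d\varphi=\alpha'(u_0)\,du_0+\beta'(u_1)\,du_1$$
never vanish together on $Y$. As $A$ misses the sets $Z'$, the map $\varphi$ is a submersion on each stratum of $A$.

Thom's lemma gives $A\cong N\times(0,c_2)$. Let $\theta$ act on the second factor by a compactly supported homeomorphism sending $c_0$ to $c_1$, and by the identity outside $A$. Each point stays in its stratum, and all the assertions follow. $\square$

**Proposition 3.4.** *Let $f\colon Y'\to Y$ be a domination between collared models, let $\varepsilon>0$, and let $C\subset X$ be compact. There is a homeomorphism $h\colon(Y',\partial Y')\to(Y,\partial Y)$ which is $\varepsilon$-close to $f$, is the identity on $C$, and respects the partition.*

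**Proof.** Let $t$ and $t'$ be the collar functions. For small $\delta$, let $e_\delta\colon Y\to\{t\ge\delta\}$ be the homeomorphism which compresses the collar interval $[0,2\delta]$ affinely onto $[\delta,2\delta]$, and is the identity elsewhere. It respects the partition, fixes $C$, and tends uniformly to the identity as $\delta\to0$. Define $e'_{\delta'}$ on $Y'$ in the same way.

Choose $\eta$ such that $f$ sends points at distance less than $2\eta$ to points at distance less than $\varepsilon/2$. Apply lemma 3.3 on $Y'$, with $u_0=t'$ and $u_1=t\circ f$. Take $\delta$ so small that $e_\delta$ moves points by less than $\varepsilon/2$, and $\delta'$ so small that $e'_{\delta'}$ moves points by less than $\eta$.

Being the identity on $X$, the map $f$ is a homeomorphism from $\{u_1\ge\delta\}$ onto $\{t\ge\delta\}$. The composition
$$h=e_\delta^{-1}\circ f\circ\theta\circ e'_{\delta'}$$
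has the required properties. $\square$

### 3.3 The space $\widehat X$ is a polyhedron

**Proof of theorem 1.5.** Enumerate $B(X)=\{b_1,b_2,\dots\}$; this is where the countability of $\mathbb K$ is used. Start with any model $Y_0$. By lemma 3.2, choose inductively a collared model $Y_n$ dominating the closure of the graph of $b_n$ in $Y_{n-1}\times\mathbb R$. Let $f_n\colon Y_{n+1}\to Y_n$ be the domination.

The coordinates of $Y_n$ restrict to elements of $B(X)$. By proposition 2.2, the identity of $X$ extends to surjections $\pi_n\colon\widehat X\to Y_n$, with $\pi_n=f_n\circ\pi_{n+1}$. These maps together separate points, since $b_n$ factors through $\pi_n$. Fix a metric on $\widehat X$. By compactness, there are numbers $\varepsilon_n\to0$ such that all the fibres of $\pi_n$ have diameter less than $\varepsilon_n$. Fix also an increasing sequence of compact sets $C_n$ with union $X$.

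We construct homeomorphisms of pairs $H_n\colon (Y_n,\partial Y_n)\to (Y_1,\partial Y_1)$, starting from the identity $H_1$. Given $H_n$, put $F_n=H_n\circ\pi_n$. This map has the same fibres as $\pi_n$, so there is $r_n\in(0,1]$ such that
$$d(x,x')\ge\varepsilon_n\ \Longrightarrow\ |F_n(x)-F_n(x')|\ge r_n .\tag{2}$$
By proposition 3.4, choose a homeomorphism $h_n\colon Y_{n+1}\to Y_n$ which fixes $C_n$ and respects the partition, and put $H_{n+1}=H_n\circ h_n$. We take $h_n$ so close to $f_n$ that
$$\sup|F_{n+1}-F_n|\le 2^{-n-2}\min(r_1,\dots,r_n).$$

The maps $F_n$ converge uniformly to a map $F\colon\widehat X\to Y_1$, and $\sup|F-F_n|\le r_n/4$. By (2), $F$ is injective. It is onto, as a uniform limit of surjections from a compact space. So $F$ is a homeomorphism.

Each $F_n$ sends $\partial X$ into the closed set $\partial Y_1$, hence so does $F$. On $C_n$ we have $F=F_n$, so $F$ sends $X$ into $X$ and respects the partition. Thus $(\widehat X,\partial X)\cong(Y_1,\partial Y_1)$, and $\partial X$ is collared.

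Finally, as $\psi$ is proper, $u_1=1/(1+\psi)$ extends by $0$ to a continuous semialgebraic function on $Y_1$. Apply lemma 3.3 with $u_0$ the collar function of $Y_1$ and $\delta=1/(1+R)$. The map $\theta\circ e_{\delta'}\circ F$ is the homeomorphism we want. $\square$

### 3.4 The components of non-zero Euler class are disc bundles

**Proof of theorem 1.2 and corollary 1.3.** Let $X_0$ be the component considered. By Hitchin's theorems [Hi1, Hi2], it is the interior of a compact manifold $D$. This is the disc bundle of $E_{g,k}$ in the first case, and a ball of dimension $(2g-2)\dim G$ in the second. In both cases $\dim D\ge6$.

By lemma 2.1 and Sard's theorem, $M=\{\psi\le R\}\subset X_0$ is a compact manifold with boundary $\{\psi=R\}$, for some arbitrarily large $R$. By theorem 1.5, $(\widehat{X_0},\partial X_0)\cong(M,\partial M)$. In particular $M$ and $D$ have homeomorphic interiors. It remains to prove that $M\cong D$, and we use the usual $h$-cobordism argument.

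Identify the two interiors. Let $D'\cong D$ be the complement of an open collar in $D$, and put $W=M\smallsetminus\operatorname{int}D'$. Then $W\smallsetminus\partial M\cong\partial D\times[0,1)$, so $\partial D'\to W$ is a homotopy equivalence.

The end of $W\smallsetminus\partial M$ has two cofinal families of product neighbourhoods: the sets $\partial D\times[s,1)$, and the collars of $\partial M$ with $\partial M$ removed. Inclusions within one family are homotopy equivalences. Interleaving the families shows that inclusions between them are too. Hence $\partial M\to W$ is a homotopy equivalence, and $W$ is an $h$-cobordism.

The rank of $E_{g,k}$ is at least $2$, so its sphere bundle has the same fundamental group as its base. In all cases, then, $\pi_1(\partial D)$ is trivial, or $\pi_1\Sigma_g$, or $\mathbb Z^{2g}$. These groups have trivial Whitehead group [BHS, Wa]. By the topological $s$-cobordism theorem [KS], an $h$-cobordism of dimension at least $6$ with such a fundamental group is a product. Therefore $M\cong D$. $\square$

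### 3.5 Degeneracy of the oriented compactification

We shall find a fat tree $T$ and a trace function with the following behaviour. As $\rho\to T$, the function has only finitely many limit values, and it has at least two.

#### 3.5.1 Twisting a graph of groups

Consider a finite connected graph of groups with at least one edge, with fundamental group $\Lambda$ and Bass–Serre tree $T$. Suppose that:

- **(G1)** each vertex group is a non-abelian free group, embedded in $PSL(2,\mathbb R)$;
- **(G2)** each edge group is a maximal cyclic subgroup at both ends, and its generator maps to hyperbolic elements of the same translation length;
- **(G3)** for each edge, the attracting point of this generator is marked at one end and its repelling point at the other, and the points marked at any one vertex lie in distinct orbits of the vertex group.

In a vertex group, the stabilizer of a marked point is solvable and free, hence cyclic, hence equal to the edge group. So the edges of $T$ at a vertex correspond bijectively to the translates of the marked points. The cyclic order of $\partial\mathbb H^2$ makes $T$ a fat tree. Edge groups have infinite index in vertex groups, so the action is minimal and fixes no point and no end.

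The next lemma is a variant of a construction in [Wo].

**Lemma 3.5.** *There is an analytic family $\rho_t\colon\Lambda\to PSL(2,\mathbb R)$, $t\in\mathbb R$, conjugate on each vertex group to the given embedding, which converges to the fat tree $T$ as $t\to+\infty$.*

**Proof.** For each vertex $v$ of $T$ take a plane $\mathbb H^2_v$, with the given action of the stabilizer of $v$, so that $\Lambda$ acts on the union of these planes. Pick any point $o_v\in\mathbb H^2_v$.

For each edge $[v,v']$ choose, equivariantly, an orientation-preserving isometry $\mathbb H^2_{v'}\to\mathbb H^2_v$ commuting with the edge group. Compose it with the translation of length $t$ along the axis of that group, towards the point marked in $\partial\mathbb H_v^2$. Since $T$ is a tree, this identifies all the planes with one another. We obtain $\rho_t$, and we put $\phi_t(v)=o_v$.

Seen from $\mathbb H^2_v$, the point $o_{v'}$ is at distance $t+O(1)$ from $o_v$ and tends to the marked point of the edge. The same holds with $v$ and $v'$ exchanged. Distinct edges at a vertex have distinct marked points. So a reduced edge path of length $n$ gives a broken geodesic with sides $t+O(1)$ and angles bounded away from $0$.

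The endpoints of this path are therefore at distance $nt+O(1)$. Seen from its first vertex, its last point tends to the marked point of its first edge. As $d(\rho_t(\gamma)o_v,o_{\gamma v})$ does not depend on $t$, (T1) and (T2) follow. $\square$

#### 3.5.2 Rigidity of traces

Let $\Gamma$ act on $T$ through a surjection onto $\Lambda$. The use of an irrational rotation in the next lemma comes from Wolff's rigidity theorem for non-discrete representations [Wo].

**Lemma 3.6.** *Let $v$ be a vertex whose group contains a non-trivial elliptic element, and let $\gamma\in\Gamma$ fix $v$. There is a finite set $E_\gamma\subset\mathbb R$ such that the distance from $|\operatorname{Tr}\rho_j(\gamma)|$ to $E_\gamma$ tends to $0$, for every sequence of representations $\rho_j$ of $\Gamma$ converging to $T$.*

**Proof.** Let $\sigma$ be the given map from the stabilizer of $v$ in $\Gamma$ to $PSL(2,\mathbb R)$. Use the disc model, and conjugate so that $\phi_j(v)=0$. For a neighbour $x$ of $v$, let $\xi_j(x)$ be the radial projection of $\phi_j(x)$ to the unit circle. It lies within Euclidean distance $e^{-t_j+o(t_j)}$ of $\phi_j(x)$.

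By (T1) and the cosine law, $|\xi_j(x)-\xi_j(y)|\ge e^{-o(t_j)}$ for distinct neighbours $x,y$. By (T2), any three of these points eventually have the cyclic order prescribed by $T$. If $\gamma$ fixes $v$, then $\rho_j(\gamma)$ moves $0$ by $o(t_j)$, so it is $e^{o(t_j)}$-Lipschitz on the closed disc. With (T1), this gives
$$|\rho_j(\gamma)\xi_j(x)-\xi_j(\gamma x)|\le e^{-t_j+o(t_j)}.$$

Suppose first that $\sigma(\gamma)$ is a non-trivial elliptic element. It has infinite order, since the vertex group is free. For fixed $n$ and large $j$, the estimates above show that the points $\rho_j(\gamma)^i\xi_j(x)$, $0\le i\le n$, are ordered like an orbit segment of $\sigma(\gamma)$. This order determines the number of full turns made by the segment, hence the rotation number up to $O(1/n)$. So the rotation number of $\rho_j(\gamma)$ tends to that of $\sigma(\gamma)$, and
$$|\operatorname{Tr}\rho_j(\gamma)|\to|\operatorname{Tr}\sigma(\gamma)|.\tag{3}$$

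In general, choose $\kappa$ fixing $v$ such that $\sigma(\kappa)$ is elliptic, with a lift of trace $2\cos\omega$ and $\omega/\pi$ irrational. The traces of lifts of $\sigma(\kappa^n\gamma)$ have the form $A\cos n\omega+B\sin n\omega$. So there are integers $m\ne n$ for which they lie in $(-2,2)$, and (3) applies to $\kappa$, $\kappa^m\gamma$ and $\kappa^n\gamma$.

Lift $\rho_j(\kappa)$ to a matrix $U_j$ of trace $2\cos\omega_j$, with $\omega_j\to\omega$, and lift $\rho_j(\gamma)$ to $V_j$. Then
$$\sin((m-n)\omega_j)\operatorname{Tr}V_j=\sin(m\omega_j)\operatorname{Tr}(U_j^nV_j)-\sin(n\omega_j)\operatorname{Tr}(U_j^mV_j).$$
The two traces on the right converge up to sign, to limits which do not depend on the sequence. Since $\sin((m-n)\omega)\ne0$, the lemma follows. $\square$

#### 3.5.3 A fat tree approached from two sides

We recall some facts from [Go2, Go3]. A representation of a pair of pants group $\langle u,v\rangle$ with hyperbolic boundary has a relative Euler class in $\{-1,0,1\}$, and these classes add under gluing. The class is $\pm1$ exactly when the representation is the holonomy of a hyperbolic pair of pants, and exactly when $\operatorname{Tr}u\operatorname{Tr}v\operatorname{Tr}uv<0$ for lifts to $SL(2,\mathbb R)$. All three classes occur for any boundary lengths.

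A representation of class $0$, with traces $x,y,z>2$, is faithful when $z$ is transcendental over $\mathbb Q(x,y)$. Indeed, its character is then a Galois conjugate of that of the hyperbolic pair of pants with traces $x,y,-z$.

**Proof of theorem 1.4.** Conjugating by a reflection, we may assume $0\le k\le 2g-3$.

**Step 1: the graph of groups.** Cut $\Sigma_g$ into the following four pieces.

| Piece | Topological type | Boundary curves |
|---|---|---|
| $V$ | five-holed sphere | $c,\ c',\ a_1,\ b_1,\ d$ |
| $P_a$ | pair of pants | $c,\ a_1,\ a_2$ |
| $P_b$ | pair of pants | $c',\ b_1,\ b_2$ |
| $N$ | genus $g-4$, three holes | $a_2,\ b_2,\ d$ |

Cut $N$ further into $2g-7$ pairs of pants. This presents $\Gamma=\pi_1\Sigma_g$ as the fundamental group of a graph of groups, which we modify three times.

First, write $\pi_1V=\langle c,c',a_1,b_1,d\mid cc'a_1b_1d=1\rangle$, and replace this group by its quotient $\Delta$ by the relation $c'=a_1ca_1^{-1}$. The group $\Delta$ is free on $c,a_1,b_1$. The elements $c,a_1,b_1,d$ generate pairwise non-conjugate maximal cyclic subgroups, as one sees in the abelianization.

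Second, since $c$ and $c'$ are now conjugate, fold the two corresponding edges together. This does not change the fundamental group, and it merges $P_a$ and $P_b$ into a vertex with group $\pi_1P_a*_c\pi_1P_b$.

Third, let $H=\langle a,b\rangle$ be the fundamental group of an oriented one-holed torus. Identify $P_a$ with this torus cut along $a$, and $P_b$ with the torus cut along $b$, preserving orientations. Thus $c$ and $c'$ become the boundary, $a_1,a_2$ become $a$, and $b_1,b_2$ become $b$. The two groups map onto $\langle a,bab^{-1}\rangle$ and $\langle b,aba^{-1}\rangle$, which generate $H$. Replace the merged vertex group by its quotient $H$.

We obtain a graph of groups, whose fundamental group $\Lambda$ is a quotient of $\Gamma$. Its vertices are $\Delta$, $H$ and the pairs of pants of $N$. The edges $c,a_1,b_1$ join $H$ to $\Delta$, so
$$a,\ b\ \text{ and }\ [a,b]\ \text{ are each conjugate in $\Lambda$ to an element of }\Delta.\tag{4}$$

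**Step 2: the vertex representations.** Choose $x,y$ near $4$, and absolute traces greater than $2$ for $d$ and for the interior curves of $N$, all algebraically independent. Give $a_1,a_2$ the absolute trace $x$, give $b_1,b_2$ the absolute trace $y$, and give $c$ the absolute trace $3$. Each pair of pants of $N$ then has a faithful representation of any class we choose.

*The vertex $H$.* The equation
$$x^2+y^2+z^2-xyz-2=-3$$
has two roots $z_\pm>2$, close to $8\pm\sqrt{31}$. Its left side is the trace of $[a,b]$ when $a,b,ab$ have traces $x,y,z$. As $-3<-2$, each root gives the holonomy $\sigma_\pm$ of a hyperbolic structure with geodesic boundary on the oriented one-holed torus [Go3]. The two holonomies are conjugate by an orientation-preserving homeomorphism of the circle. For both, $P_a$ and $P_b$ have the same class, which we may take to be $+1$.

*The vertex $\Delta$.* The curves $c'a_1$ and $m=cc'a_1$ cut $V$ into three pairs of pants:
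$$P_1\text{ bounded by }c',\,a_1,\,c'a_1;\qquad P_2\text{ bounded by }c,\,c'a_1,\,m;\qquad P_3\text{ bounded by }m,\,b_1,\,d.$$
In $\Delta$ we have $c'a_1=a_1c$ and $m=ca_1c$. Hence $\Delta=F*_m\pi_1P_3$, where $F=\langle c,a_1\rangle=\langle c,m\rangle$.

Represent $F$ as the holonomy of a hyperbolic pair of pants with boundary $c,a_1,a_1c$, with the prescribed traces for $c$ and $a_1$. Then $P_1$ has class $\pm1$, with a sign we may choose. Take lifts with $\operatorname{Tr}c,\operatorname{Tr}a_1>2$, so that $\operatorname{Tr}a_1c<-2$. Then
$$\operatorname{Tr}m=\operatorname{Tr}c\,\operatorname{Tr}a_1c-\operatorname{Tr}a_1<-2,$$
so $P_2$ has class $0$. Give $P_3$ a hyperbolic structure of either sign, with the required boundary lengths.

There remains a twist parameter $s$ along $m$. By lemma 3.5, applied to $F*_m\pi_1P_3$, each non-trivial element of $\Delta$ has non-trivial image for some $s$. By analyticity, the representation of $\Delta$ is faithful for all but countably many $s$.

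The geodesic $m$ is primitive and is not a boundary curve of the pair of pants of $F$, so it is not simple. Hence some $u\in F$ has an axis crossing that of $m$. The axis of $v=b_1$ is disjoint from that of $m$. In a basis where $m$ is diagonal, this means $u_{12}u_{21}>0$ and $v_{12}v_{21}<0$. After twisting by $s$, the trace of $uv$ is
$$u_{11}v_{11}+u_{22}v_{22}+u_{21}v_{12}\,e^{s}+u_{12}v_{21}\,e^{-s}.$$
The last two coefficients have opposite signs, so this trace takes all real values. We can thus fix $s$ so that $\Delta$ is embedded in $PSL(2,\mathbb R)$ and contains a non-trivial elliptic element.

**Step 3: two families with one limit.** At the vertex $H$, let the edges $a_1,a_2$ mark the two different fixed points of $a$, and let $b_1,b_2$ mark those of $b$. Mark the other edges arbitrarily. In a free group no non-trivial element is conjugate to its inverse, so (G1)–(G3) hold.

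The embeddings $\sigma_+$ and $\sigma_-$ define the same cyclic orders, hence the same fat tree $T$. Lemma 3.5 gives two families $\rho_t^\pm$ of representations of $\Gamma$, both converging to $T$. Their common Euler class is
$$2\pm1\pm1+j,\qquad |j|\le 2g-7,$$
where the signs come from $P_1$ and $P_3$, and $j$ comes from $N$. The signs and $j$ can be chosen freely. Since $g\ge4$, we can make this class equal to any $k\in\{0,\dots,2g-3\}$.

**Step 4: conclusion.** Let $\alpha,\beta\in\Gamma$ map to $a,b\in\Lambda$, and put $\zeta(\rho)=|\operatorname{Tr}\rho(\alpha\beta)|$. This function is continuous on $m^o_{g,k}$, and $\zeta(\rho^\pm_t)=z_\pm$.

By (4) and lemma 3.6, as $\rho\to T$ the absolute traces of $\rho(\alpha)$, $\rho(\beta)$ and $\rho([\alpha,\beta])$ approach finite sets. By the formula for the trace of a commutator, $\zeta(\rho)$ is a root of a monic quadratic polynomial whose coefficients approach a finite set. So $\zeta(\rho)$ approaches a finite set $E$, which contains $z_+$ and $z_-$.

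Choose disjoint open intervals around the points of $E$. For every small neighbourhood $U$ of $T$, the set $\zeta(U\cap m^o_{g,k})$ lies in their union and meets at least two of them. Hence $U\cap m^o_{g,k}$ is disconnected. In a manifold with boundary, on the contrary, every point has arbitrarily small neighbourhoods which meet the interior in a connected set. $\square$

**Remark 3.7.** The bounded function $\zeta/(1+\zeta)$ extends to the real spectrum compactification, which therefore separates the two families. We do not know for which Euler classes the conclusion of theorem 1.4 holds in genus $2$ and $3$.
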